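\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symplectic Nielsen realisation]{Commuting mapping classes and\\
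symplectic Nielsen realisation for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every polarised K3 surface of large degree has two commuting symplectic mapping
classes which can be represented by commuting diffeomorphisms, but not by
commuting symplectomorphisms, even after passing to powers. Hence no finite index
subgroup of its symplectic mapping class group lifts to the symplectomorphism
group. We also find simply-connected manifolds on which such a pair of classes is
smoothly trivial.

The obstruction is a characteristic number of a symplectic fibration over the
torus. When it is non-zero, the Hofer norm of the commutators of the monodromies
grows quadratically.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Overview}
Let $(M,\omega)$ be a closed symplectic manifold. Call a subgroup
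$G\subset\pi_0\Symp(M)$ \emph{realisable} if the projection
$$
\Symp(M)\longrightarrow \pi_0\Symp(M)
$$
has a homomorphic section over $G$. The generalised Nielsen realisation problem
asks which subgroups are realisable, and in the first place whether the whole
group is, possibly after passing to finite index.

The analogous problem for diffeomorphisms has a long history, surveyed in
\cite{MT}. On surfaces, finite groups lift \cite{Ker}, while the whole mapping
class group does not once the genus is large \cite{Mor,Mar}. For the K3 manifold,
the group $\pi_0\Diff$ does not lift \cite{GKT}, and neither do some of its finite
subgroups \cite{BK,FL}. These results leave the symplectic problem for K3 surfaces
open: the image of $\pi_0\Symp$ in $\pi_0\Diff$ has infinite index, and the kernel
can be infinite \cite{Sei}. We answer it for all but finitely many degrees of
polarisation. Free groups are always realisable, and the failure occurs for the
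next simplest torsion-free group.

\begin{theorem}\label{th:K3}
Let $X$ be a K3 surface with a primitive ample line bundle of degree $2k\ge 4800$,
equipped with a K\"ahler form in the first Chern class of that bundle. There is a
subgroup $G\cong\Z^2$ of $\pi_0\Symp(X)$ with the following properties.
\begin{enumerate}
\item[(a)] No finite index subgroup of $G$ is realisable.
\item[(b)] Two generators of $G$ are smoothly isotopic to diffeomorphisms with
disjoint supports. In particular, $G\to\pi_0\Diff(X)$ lifts to $\Diff(X)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For $X$ as above, no finite index subgroup of $\pi_0\Symp(X)$ is realisable.\qed
\end{corollary}

\subsection{Smoothly trivial mapping classes}
Part (b) shows that the obstruction is not a smooth one. In the next theorem, the
group is invisible to homology, or to smooth topology altogether.

\begin{theorem}\label{th:torelli}
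Let $n=2$ or $n\ge 4$. There is a closed simply-connected symplectic $2n$-manifold
$M$ and a subgroup $G\cong\Z^2$ of $\pi_0\Symp(M)$ such that no finite index
subgroup of $G$ is realisable, and:
\begin{enumerate}
\item[(a)] if $n=2$, then $G$ acts trivially on $H_*(M;\Z)$;
\item[(b)] if $n\ge 4$, then $G$ lies in the kernel of
$\pi_0\Symp(M)\to\pi_0\Diff(M)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound in Theorem~\ref{th:K3} is not optimal; the same construction works in
degree $136$, for instance. We do not settle the case of quartic surfaces, nor the
case $n=3$ of Theorem~\ref{th:torelli}.
\end{remark}

\subsection{An obstruction from fibrations over the torus}
Let $T=\R^2/\Z^2$. By a \emph{symplectic fibration} over $T$ we mean a smooth
bundle $E\to T$ with closed fibres, together with a closed 2-form $\Omega$ on $E$
which is symplectic on each fibre. Let $(M,\omega)$ be the fibre over $0$, of
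dimension $2n$. Parallel transport along the two co-ordinate circles gives the
\emph{monodromies} $f,g\in\Symp(M)$, which commute up to Hamiltonian isotopy. Put
$$
\kappa(E)=\int_E\Omega^{n+1}.
$$
We say that $E$ is \emph{trivial near} a compact set $A\subset M$ if the inclusion
of some neighbourhood $U$ of $A$ extends to an embedding $T\times U\to E$ over $T$
which pulls $\Omega$ back to $\omega|_U$.

Below, $\|\cdot\|$ is the Hofer norm. The minimal Chern number is taken to be
$\infty$ when $c_1$ vanishes on $\pi_2$. Heavy sets, in the sense of Entov and
Polterovich, are recalled in Section~\ref{sec:obstruction}.

\begin{theorem}\label{th:obstruction}
Suppose that $M$ is simply-connected, has minimal Chern number at least $n+1$, and
that the ring $H^{even}(M;\R)$ is generated by $H^2(M;\R)$. Let $E\to T$ be a
symplectic fibration with fibre $M$ which is trivial near a heavy set. Then for
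all $m\ge 1$,
\begin{equation}\label{eq:quadratic}
\big\|[f^m,g^m]\big\|\ \ge\ m^2\cdot\frac{|\kappa(E)|}{(n+1)\int_M\omega^n}.
\end{equation}
If $\kappa(E)\neq0$, then $f,g$ generate a subgroup $\Z^2\subset\pi_0\Symp(M)$,
and no finite index subgroup of it is realisable.
\end{theorem}

\subsection{Outline of the proofs}
If the classes of $f$ and $g$ had commuting representatives, the left hand side of
(\ref{eq:quadratic}) would grow at most linearly. On the other hand, $[f^m,g^m]$
is the holonomy around a square made of $m^2$ fundamental domains of $T$. It is
generated by a Hamiltonian which vanishes on the heavy set and has mean value
proportional to $m^2\kappa(E)$. Spectral invariants turn this into a lower bound
for the Hofer norm. The details are in Section~\ref{sec:obstruction}.

The main task is to find fibrations with $\kappa\ne0$. In
Section~\ref{sec:rational} we blow up $\P^1\times\P^1$ at eight points of an
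elliptic curve, and let some of the points travel around the curve in one
direction and some in the other. Over a torus of parameters, points of the two
kinds are forced to collide. We give the points different weights so that the
fibres stay K\"ahler, and then each collision contributes to $\kappa$. The
antidiagonal, a Lagrangian sphere, is not affected by the motion.

Rational surfaces violate the Chern number hypothesis, so we modify the fibres
near the elliptic curve. A branched double cover gives Theorem~\ref{th:K3}
(Section~\ref{sec:K3}), and knot surgery gives Theorem~\ref{th:torelli}
(Section~\ref{sec:torelli}).

\subsection{Related approaches}
The closest earlier work concerns the flux homomorphism. Kawasaki and Kimura
\cite{KK}, and Kawasaki, Kimura, Matsushita and Mimura \cite{KKMM}, evaluated
Calabi quasimorphisms on commutators. The latter paper proves that commuting
elements of $\Symp_0$ of a surface of genus at least two have orthogonal fluxes;
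see \cite{KKMMM} for higher dimensions. The idea of playing the Calabi invariant
of a commutator against a linear bound comes from these papers. Their results
concern $\Symp_0/\Ham$, which is trivial for our manifolds.

Lemma~\ref{lem:hofer} below adapts the Hofer norm estimates of Polterovich
\cite{Pol} and Ostrover \cite{Ost}, and rests on a theorem of McDuff \cite{McD}.
Further failures of smooth realisation in dimension four, again for finite groups,
are in \cite{AB}. We are not aware of an earlier obstruction to realising
subgroups of $\pi_0\Symp$, in dimension at least four, which does not come from
the smooth problem.

\section{The obstruction}\label{sec:obstruction}

\subsection{Spectral invariants and heavy sets}
For a Hamiltonian $H\colon[0,1]\times M\to\R$, let $c(H)$ be the spectral
invariant of the unit of quantum cohomology \cite{Oh}. We use the sign conventions
of \cite{EP} and the following standard properties.
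\begin{itemize}
\item We have $c(0)=0$ and $c(H+a(t))=c(H)+\int_0^1a(t)\,dt$. If $H\le H'$, then
$c(H)\le c(H')$.
\item For mean-normalised $H$, the number $c(H)$ depends only on the element
$\tilde\phi$ of the universal cover of $\Ham(M)$ that $H$ generates, and
$c(\tilde\phi\tilde\psi)\le c(\tilde\phi)+c(\tilde\psi)$.
\end{itemize}
Put $\bar c(\tilde\phi)=\lim_k c(\tilde\phi^k)/k$, and for a function $F$ on $M$
put $\zeta(F)=\lim_k c(kF)/k$. Subadditivity gives
$\bar c(\tilde\phi)\le c(\tilde\phi)$ and $\zeta(F)\le c(F)$.

\begin{definition}[\cite{EP}]
A compact set $A\subset M$ is \emph{heavy} if $\zeta(F)\ge\min_AF$ for every
$F\in C^\infty(M)$.
\end{definition}

The whole of $M$ is heavy. We quote three results.

\begin{theorem}[McDuff {\cite[Theorem 1.3(i),(ii)]{McD}}]\label{th:mcduff}
Suppose that $M^{2n}$ has minimal Chern number at least $n+1$, and that its even
cohomology is generated by $H^2$. Then $\bar c(\tilde\phi)$ depends only on the
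image of $\tilde\phi$ in $\Ham(M)$.
\end{theorem}

\begin{theorem}[Fukaya, Oh, Ohta and Ono {\cite[Theorem 1.6]{FOOO}}]
\label{th:fooo}
Let $A\subset M$ be a relatively spin Lagrangian submanifold with a weak bounding
cochain $b$, the bulk deformation being zero. If the unit has non-zero image under
the map $QH^*(M)\to HF^*((A,b),(A,b))$ over the Novikov field, then $A$ is heavy.
\end{theorem}

\begin{theorem}[Entov and Polterovich {\cite[Theorem 1.7]{EP}}]\label{th:product}
Suppose that $M_1$, $M_2$ and $M_1\times M_2$ have rational symplectic classes and
are strongly semipositive. If $A_i\subset M_i$ are heavy, then so is
$A_1\times A_2$.
\end{theorem}

Strong semipositivity holds for any $2n$-manifold of minimal Chern number at least
$n+1$. The following consequence of Theorem~\ref{th:fooo} is known to experts;
compare \cite{Sun}.

\begin{lemma}\label{lem:sphere}
In a closed symplectic $4$-manifold $X$ of minimal Chern number at least $3$,
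every Lagrangian sphere $A$ is heavy.
\end{lemma}

\begin{proof}
Choose a generic compatible almost complex structure. Unparameterised simple
spheres form moduli spaces of dimension $2c_1-2$, and simple discs with boundary
on $A$ form moduli spaces of dimension $\mu-1$. So all of them have positive Chern
number or Maslov index. The class of any non-constant disc is a positive
combination of classes of simple curves \cite{Laz}. Hence every non-constant
stable disc has $\mu>0$.

Since $\pi_2(X)\to\pi_2(X,A)$ is onto, this forces $\mu\ge6$. For degree reasons,
such discs contribute neither to the obstruction $\mathfrak m_0$, nor to the
differential $\mathfrak m_1$, nor to the image of the unit. Thus $b=0$ is a
bounding cochain, Floer cohomology is the ordinary cohomology of $A$, and the unit
maps to the unit. Apply Theorem~\ref{th:fooo}.
\end{proof}

\subsection{A lower bound for the Hofer norm}
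Recall that $\|\phi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over
all Hamiltonians $H$ generating $\phi$.

\begin{lemma}\label{lem:hofer}
Let $M$ be as in Theorem~\ref{th:mcduff}. Suppose that $\phi$ is generated by a
Hamiltonian $K$ which vanishes on a heavy set $A$ at all times. Then
$$
\|\phi\|\ge|\langle K\rangle|,\qquad\text{where}\quad
\langle K\rangle=\frac{\int_0^1\int_MK_t\,\omega^n\,dt}{\int_M\omega^n}.
$$
\end{lemma}

\begin{proof}
Reparameterise time so that $K_t=0$ near $t=0,1$, and let $K^{(k)}$ be the
concatenation of $k$ copies of $K$. It vanishes on $A$. So for any $\epsilon>0$
there is $F\in C^\infty(M)$ such that $F\le K^{(k)}_t$ for all $t$, and
$F\ge-\epsilon$ on $A$. Then
$$
c(K^{(k)})\ge c(F)\ge\zeta(F)\ge-\epsilon,
$$
and therefore $c(K^{(k)})\ge0$. Let $\tilde\phi$ be the lift of $\phi$ determined
by $K$. Normalising $K^{(k)}$ gives $c(\tilde\phi^k)\ge-k\langle K\rangle$, so
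$\bar c(\tilde\phi)\ge-\langle K\rangle$.

Now let $H$ be any mean-normalised Hamiltonian generating $\phi$. By
Theorem~\ref{th:mcduff} we may compute $\bar c(\tilde\phi)$ from $H$. Hence
$$
-\langle K\rangle\le c(H)\le\int_0^1\max H_t\,dt
\le\int_0^1(\max H_t-\min H_t)\,dt,
$$
which shows that $\|\phi\|\ge-\langle K\rangle$. The Hamiltonian $-K_{1-t}$
generates $\phi^{-1}$ and also vanishes on $A$. The same argument applied to it
gives $\|\phi\|=\|\phi^{-1}\|\ge\langle K\rangle$.
\end{proof}

\subsection{Proof of the obstruction theorem}

\begin{proof}[Proof of Theorem~\ref{th:obstruction}]
Pull $E$ back to the square $[0,m]^2$ with co-ordinates $(s,t)$. Trivialise it by
parallel transport, first along the bottom side and then upwards. In this
trivialisation,
$$
\Omega=\omega+\theta\wedge ds+R\,ds\wedge dt,
$$
where $\theta$ is a 1-form and $R$ is a function on $M$, both depending on
$(s,t)$, and $\theta=0$ for $t=0$. The equation $d\Omega=0$ gives
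$\partial_t\theta=-d_MR$. So along the top side we have $\theta=-d_MK_s$, where
$$
K_s=\int_0^mR(s,t,\cdot)\,dt.
$$
Parallel transport along the top side is therefore the Hamiltonian flow of $K_s$
for $s\in[0,m]$, and along the other three sides it is the identity. The holonomy
around the square is a commutator of $f^m$ and $g^m$. Thus $K$ generates
$[f^m,g^m]$ up to conjugation and inversion, neither of which affects the Hofer
norm. The case $m=1$ confirms that $f$ and $g$ commute in $\pi_0\Symp(M)$.

Let $U$ be the neighbourhood of the heavy set over which $E$ is trivial. The
constant sections of $T\times U$ are horizontal, so our trivialisation extends the
given one. Hence $R$ and $K$ vanish on $U$. Moreover
$\Omega^{n+1}=(n+1)R\,\omega^n\wedge ds\wedge dt$, and the square covers $T$
exactly $m^2$ times. So
$$
(n+1)\int_0^m\int_MK_s\,\omega^n\,ds=m^2\kappa(E).
$$
After rescaling time, Lemma~\ref{lem:hofer} gives (\ref{eq:quadratic}).

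Assume that $\kappa(E)\ne0$. Since $M$ is simply-connected, two symplectomorphisms
$u,v$ in the same mapping class differ by an element of $\Ham(M)$; put
$\rho(u,v)=\|uv^{-1}\|$. The Hofer norm is invariant under conjugation by all of
$\Symp(M)$, so
$$
\rho(u_1u_2,v_1v_2)\le\rho(u_1,v_1)+\rho(u_2,v_2),\qquad
\rho(u^{-1},v^{-1})=\rho(u,v).
$$
Let $G\subset\pi_0\Symp(M)$ be generated by $f$ and $g$. If a finite index
subgroup of $G$ is realisable, then for some $r\ge1$ the classes of $f^r,g^r$ have
commuting representatives $f',g'$. Comparing the two commutators letter by letter,
we get
$$
\big\|[f^{rm},g^{rm}]\big\|=\rho\big([f^{rm},g^{rm}],[f'^m,g'^m]\big)
\le2m\big(\rho(f^r,f')+\rho(g^r,g')\big).
$$
This contradicts (\ref{eq:quadratic}) for large $m$.

Finally, every proper quotient of $\Z^2$ has a finite index subgroup which is
trivial or infinite cyclic, and such subgroups are realisable. So $G\cong\Z^2$.
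\end{proof}

\section{A torus of rational elliptic surfaces}\label{sec:rational}

\subsection{Moving points on an elliptic curve}
Let $Q=\P^1\times\P^1$ and $H=\cO(1,1)$, and let $\omega_Q$ be the product
Fubini--Study form in $c_1(H)$. The graph $A\subset Q$ of the antipodal map is a
Lagrangian sphere disjoint from the diagonal. Choose a smooth curve $C\in|2H|$ so
close to twice the diagonal that it misses $A$. Fix a neighbourhood $U$ of $A$
whose closure misses $C$.

The curve $C$ has genus one. Choose an origin $o\in C$ with
$\cO(2H)|_C\cong\cO(8o)$, and identify $C$ with $\R^2/\Z^2$ as an oriented Lie
group, with co-ordinates $x_1,x_2$. Let
$$
B=\Big\{(p_1,\ldots,p_8)\in C^8:\ \sum p_i=0\Big\}.
$$
Blow up $Q\times B$ along the sections $p_1,\ldots,p_8$ in this order, each time
placing the section on the proper transform of $C\times B$. The result is a
holomorphic family $\cY_B\to B$ of smooth surfaces $Y_p$. Denote by
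$\cC\cong C\times B$ the final proper transform, and by $\cE_i$ the total
transforms of the exceptional divisors. Their restrictions to a fibre are denoted
by $\tilde C$ and $E_i$. We have $\cO(\cC)=2H-\sum\cE_i$, and $\cE_i$ meets $\cC$
in the graph $\Gamma_i$ of $p_i$. In each fibre, $\tilde C$ is an anticanonical
curve with trivial normal bundle.

Our construction depends on vectors $a,b\in\Z^8$ and positive integers
$t_1,\ldots,t_8,d$. Put $e_{ij}=(a_i-a_j)(b_i-b_j)$, and assume the following.
\begin{enumerate}
\item[(D1)] $\sum a_i=\sum b_i=0$, and $a_ib_i=0$ for each $i$.
\item[(D2)] If $j<i$ and $e_{ij}\ne0$, then $t_j>t_i$.
\item[(D3)] $d>2\max t_i$.
\end{enumerate}
Choose $(q_1,\ldots,q_8)\in B$ such that the $q_i$ have pairwise distinct first
co-ordinates and pairwise distinct second co-ordinates. Define a smooth map
$T\to B$ by
$$
p_i(s_1,s_2)=q_i+(a_is_1,\,b_is_2).
$$
The points $p_i(s)$ and $p_j(s)$ can coincide only if $e_{ij}\neq0$, that is, only
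if one of them moves horizontally and the other vertically. In particular no three
points coincide, and no two coincide over the co-ordinate circles of $T$.

Let $\cY\to T$ be the pullback of $\cY_B$, with fibres $Y_s$. We keep the notation
$\cC,\cE_i,\Gamma_i$ for the pullbacks. Note that $T\times(Q\setminus C)$ is an
open subset of $\cY$. In $H^2(\cC)=H^2(C\times T)$ we have
\begin{equation}\label{eq:classes}
H=4\,dx_1\wedge dx_2,\qquad
[\Gamma_i]=(dx_1-a_i\,ds_1)\wedge(dx_2-b_i\,ds_2).
\end{equation}
It follows that $\Gamma_i\cdot\Gamma_j=e_{ij}$ and $H\cdot\Gamma_i=4a_ib_i=0$. By
(D1), we also have $2H-\sum[\Gamma_i]=0$. So the normal bundle of $\cC\subset\cY$
is topologically trivial.

\begin{lemma}\label{lem:pencil}
There is a smooth map $z\colon\cY\to\P^1$ with $z^{-1}(0)=\cC$, whose restriction
to each $Y_s$ is the holomorphic map given by the anticanonical pencil.
\end{lemma}

\begin{proof}
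On $C\times B$, the bundle $\cO(\cC)|_\cC$ is trivial along each copy of $C$, so
it is pulled back from a line bundle $\cN$ on $B$. Since $H^1(Y_p,\cO)=0$, the
direct image $V$ of $\cO(\cC)$ on $B$ fits into an exact sequence
$0\to\cO\to V\to\cN\to0$. We have just seen that $\cN$ is topologically trivial
over $T$. Choose a smooth section $\sigma_1$ of $V$ over $T$ which maps to a
nowhere zero section of $\cN$. Let $\sigma_0$ be the section defining $\cC$. Then
$\sigma_0$ and $\sigma_1$ have no common zeros on any $Y_s$, and we put
$z=\sigma_0/\sigma_1$.
\end{proof}

Fix $\epsilon>0$ so small that $W=\{|z|\le2\epsilon\}$ misses $T\times\bar U$ and
$z$ is a fibrewise submersion on $W$. Then $W$ is a tubular neighbourhood of
$\cC$.

\subsection{The symplectic form}
Consider the line bundle $\cL=dH-\sum t_i\cE_i$. By (D3) we can choose a rational
number $\delta$ with $\max t_i<\delta<d/2$. Then
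\begin{equation}\label{eq:decomp}
\cL=(d-2\delta)H+D,\qquad D=\delta\,\cC+\sum(\delta-t_i)\,\cE_i.
\end{equation}
Here $D$ is effective, and its support $|D|$ is the whole preimage of $C\times B$.

\begin{lemma}\label{lem:ample}
The restriction $L$ of $\cL$ to $Y_s$ is ample for every $s\in T$.
\end{lemma}

\begin{proof}
We use the Nakai criterion. By (D3), $L^2=2d^2-\sum t_i^2>0$. An irreducible curve
which is not contracted in $Q$ meets $H$ positively, and meets the $E_i$ and the
nef divisor $\tilde C$ non-negatively. So $L$ is positive on it by
(\ref{eq:decomp}). A contracted irreducible curve has class $E_i$, or class
$E_j-E_i$ where $j<i$ and $p_i(s)=p_j(s)$. The degree of $L$ on it is $t_i$ or
$t_j-t_i$ respectively, which is positive by (D2).
\end{proof}

\begin{lemma}\label{lem:form}
There is a closed $2$-form $\Omega$ on $\cY$ in the class $c_1(\cL)$ which is
K\"ahler on each fibre, and equals $(d-2\delta)\,\omega_Q$ on $T\times U$.
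\end{lemma}

\begin{proof}
We work over the open subset of $B$ where $L$ is ample, and pull back to $T$ at
the end. Using a partition of unity on the base, choose a Hermitian metric on
$\cL$ whose Chern form $\Omega_1$ is positive on the fibres. By (\ref{eq:decomp})
and the Poincar\'e--Lelong formula, there is a smooth function $u$ on the
complement of $|D|$, tending to $-\infty$ at $|D|$, such that
$$
\Omega_1+dd^cu=(d-2\delta)\,\omega_Q .
$$
Take a smooth convex function $\chi$ with $\chi(x)=0$ for $x\le-1$ and $\chi(x)=x$
for $x\ge1$. For a constant $\lambda$, put $\Omega=\Omega_1+dd^c\chi(u+\lambda)$.
This form is equal to $\Omega_1$ near $|D|$. Away from $|D|$,
$$
\Omega=(1-\chi')\,\Omega_1+\chi'\cdot(d-2\delta)\,\omega_Q+\chi''\,du\wedge d^cu,
$$
which is positive on the fibres because $0\le\chi'\le1$ and $\chi''\ge0$. For
large $\lambda$ we have $u+\lambda>1$ on the compact set $T\times\bar U$, and
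there $\Omega=(d-2\delta)\,\omega_Q$.
\end{proof}

Thus $(\cY,\Omega)$ is a symplectic fibration which is trivial near the Lagrangian
sphere $A$.

\subsection{The characteristic number}

\begin{lemma}\label{lem:kappa}
We have
$\displaystyle\kappa(\cY)=\sum_{j<i}e_{ij}\,t_i^2\,(3t_j-t_i)$.
\end{lemma}

\begin{proof}
Suppose that we blow up a section $\Gamma$ with normal bundle $\nu$, creating an
exceptional divisor $\cE$. For a degree two class $\xi$ pulled back from before
the blowup, we have $\xi^2\cE=0$, $\xi\cE^2=-\xi\cdot\Gamma$ and
$\cE^3=-\deg\nu$. Hence
$$
(\xi-t\cE)^3=\xi^3-3t^2\,\xi\cdot\Gamma+t^3\deg\nu.
$$
At the $i$th step, $\Gamma=\Gamma_i$ and $\xi=dH-\sum_{j<i}t_j\cE_j$. By
(\ref{eq:classes}), $\xi\cdot\Gamma_i=-\sum_{j<i}t_je_{ij}$. The bundle $\nu$ is
an extension of the restriction of $2H-\sum_{j<i}\cE_j$ by the trivial bundle
$TC$, so $\deg\nu=-\sum_{j<i}e_{ij}$. Since $H^3=0$ on $Q\times T$, summing over
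$i$ gives the formula.
\end{proof}

\section{Proof of the theorem about K3 surfaces}\label{sec:K3}

In this section we take
\begin{equation}\label{eq:data1}
\begin{gathered}
a=(1,-1,0,0,0,0,0,0),\qquad b=(0,0,1,-1,0,0,0,0),\\
(t_1,t_2,t_3,t_4)=(4,3,2,1).
\end{gathered}
\end{equation}
Conditions (D1) and (D2) hold for any $t_5,\ldots,t_8$. By Lemma~\ref{lem:kappa},
$$
\kappa(\cY)=-3(t_1-t_2)(t_3^2-t_4^2)=-9 .
$$

\subsection{Choosing the degree}

\begin{lemma}\label{lem:degree}
For every $k\ge2400$, there are positive integers $d,t_5,\ldots,t_8$ such that
{\rm(D3)} holds and $L^2=k$.
\end{lemma}

\begin{proof}
We need $h=2d^2-30-k$ to be equal to $t_5^2+\ldots+t_8^2$. Let $d_0$ be the least
positive integer with $2d_0^2\ge k+72$. Then $d_0\ge36$, and for $d=d_0$ we have
$42\le h\le4d_0+39$. If this value of $h$ is divisible by $8$, take $d=d_0+1$
instead, which increases $h$ by $4d_0+2$. In either case $42\le h\le8d+33$, and
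$h$ is not divisible by $8$.

Every integer greater than $41$ and not divisible by $8$ is a sum of four positive
squares \cite[Chapter~6]{Gro}. Each of these squares is at most $h-3\le 8d+30$,
and this is less than $d^2/4$ because $d\ge36$.
\end{proof}

The degree $136$ example from the introduction has $d=9$ and
$t_5=\ldots=t_8=4$.

\subsection{The double cover}
Let $\P^1_w\to\P^1$ be the double cover branched at $z=0$ and $z=\epsilon$, and
form the fibre product
$$
\cX=\cY\times_{\P^1}\P^1_w,\qquad \pi\colon\cX\to\cY,\qquad
w\colon\cX\to\P^1_w .
$$
This is a smooth bundle over $T$. Its fibre $X_s$ is the double cover of the
rational surface $Y_s$ branched along a smooth divisor in $|-2K_{Y_s}|$, so it is
a K3 surface. The cover $\pi$ is trivial over $\cY\setminus W$, because
$\{|z|>2\epsilon\}\subset\P^1$ is a disc containing no branch point.

Choose an exact 2-form $\beta$ on $\P^1_w$ which is supported over
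$\{|z|<2\epsilon\}$ and positive at the two ramification points. For small
$\eta>0$, put
$$
\Omega_\cX=\pi^*\Omega+\eta\,w^*\beta.
$$
This form is K\"ahler on the fibres. Indeed, near the ramification locus both
terms are semipositive, and they have no common kernel since $(\pi,w)$ is an
embedding. Elsewhere the first term is positive, and we use compactness.

Lift $T\times U$ to one sheet of the cover. We see that $(\cX,\Omega_\cX)$ is
trivial near a Lagrangian sphere. Since $\beta$ is exact,
$$
\kappa(\cX)=2\kappa(\cY)=-18.
$$

\begin{proof}[Proof of Theorem~\ref{th:K3}(a)]
Choose the parameters as in Lemma~\ref{lem:degree}. The K\"ahler class of $X_0$ is
that of the ample bundle $\pi^*L$, which has degree $2k$. This class is primitive.
To see it, note that $E_3-E_4$ is orthogonal to $\tilde C$, so it is represented
by a cycle in $Y_0\setminus W$. The cycle lifts to $X_0$, and $\pi^*L$ has degree
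$t_3-t_4=1$ on the lift.

The moduli space of primitively polarised K3 surfaces of degree $2k$ is connected
\cite[Chapter~6]{Huy}. By Moser's theorem, the surface $X$ in the statement is
therefore symplectomorphic to $X_0$. Now apply Lemma~\ref{lem:sphere} and
Theorem~\ref{th:obstruction} to $\cX$, and let $G$ be generated by the two
monodromies.
\end{proof}

\subsection{Realisation by diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{th:K3}(b)]
The smooth isotopy classes of the monodromies may be computed with any smooth
connection. Let $\ell_1,\ell_2\subset T$ be the co-ordinate circles. Over each of
them the eight points are distinct, so the order of the blowups does not matter.
Let $Y'$ be the blowup of $Q$ at the six points $q_i$ with $i\ne3,4$, and let
$C'\subset Y'$ be the proper transform of $C$. Then $Y_0$ is the blowup of $Y'$ at
$q_3,q_4\in C'$.

Over $\ell_1$ only $p_1$ and $p_2$ move. So $\cY|_{\ell_1}$ is obtained from a
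family with fibre $Y'$ by blowing up the constant sections $q_3,q_4$. In that
family, the normal bundle of $C'\times\ell_1$ is pulled back from $C'$ as a smooth
line bundle, by (\ref{eq:classes}) and the equality $a_1+a_2=0$. Hence
$C'\times\ell_1$ has a neighbourhood of the form $N\times\ell_1$, where $N$ is a
tubular neighbourhood of $C'$. We can arrange that this product structure is
fibrewise holomorphic near $q_3$ and $q_4$. A connection extending it then lifts
to the blowup. Its monodromy $f_0$ is the identity on the preimage
$\tilde N\subset Y_0$ of $N$.

Over $\ell_2$ only $p_3$ and $p_4$ move. So $\cY|_{\ell_2}$ is obtained from
$Y'\times\ell_2$ by blowing up two sections contained in $C'\times\ell_2$, and it
is a product outside a smaller neighbourhood of that set. It is also a product
near $\cC$, whose normal bundle is trivial. Choose a connection respecting both
product structures. Its monodromy $g_0$ is supported in
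$\tilde N\setminus\tilde C$. Thus $f_0$ and $g_0$ have disjoint supports, and both
are the identity near $\tilde C$.

It remains to lift to the double cover. The neighbourhood $W$ has a product
structure over $T$ which extends that of $\cC=C\times T$ and preserves $z$. Over
$\ell_j$, it differs from the product structure used above, up to isotopy, by a
loop of rotations of the normal discs. Shrink $\epsilon$, which does not change
the smooth bundle $\cX$. We can then make both connections preserve $z$ on $W$, at
the cost of composing $f_0$ and $g_0$ with powers of the meridional twist in a
collar around $W$. Place these two twists in disjoint collars, inside the region
where $f_0$ and $g_0$ are the identity. The supports remain disjoint.

The new connections preserve $z$ on $W$, and $\pi$ is unramified elsewhere, so
they lift to $\cX$. Their monodromies have disjoint supports in $X_0$.
\end{proof}

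\section{Proof of the theorem about smoothly trivial classes}\label{sec:torelli}

In this section we take $d=13$ and
\begin{equation}\label{eq:data2}
\begin{gathered}
a=(1,0,-2,0,1,0,0,0),\qquad b=(0,1,0,-2,0,1,0,0),\\
(t_1,\ldots,t_8)=(6,5,4,3,2,1,1,1).
\end{gathered}
\end{equation}
Conditions (D1)--(D3) hold. The pairs $j<i$ with $e_{ij}\ne0$ are
$12$, $14$, $16$, $23$, $25$, $34$, $36$, $45$, $56$. Listing their contributions
in this order, Lemma~\ref{lem:kappa} gives
$$
\kappa(\cY)=-325+270-17+352-52-324+22+56-5=-23.
$$
The new feature of (\ref{eq:data2}) is that $\sum t_ia_i=\sum t_ib_i=0$. By
(\ref{eq:classes}), this implies
\begin{equation}\label{eq:balanced}
[\Omega|_\cC]=\alpha\,[dx_1\wedge dx_2],\qquad\alpha=4d-\sum t_i=29.
\end{equation}

\subsection{Trivialising the fibration near the elliptic curve}
Let $(\Delta,\omega_\Delta)$ denote a small symplectic disc.

\begin{lemma}\label{lem:nbhd}
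After adding to $\Omega$ an exact form which vanishes on the fibres and is
supported near $\cC$, there is an embedding
$j\colon T\times C\times\Delta\to\cY$ over $T$, onto a neighbourhood of $\cC$,
such that $j^*\Omega=\alpha\,dx_1\wedge dx_2+\omega_\Delta$.
\end{lemma}

\begin{proof}
By (\ref{eq:balanced}), $\Omega|_\cC=\alpha\,dx_1\wedge dx_2+d\lambda$ for some
1-form $\lambda$. The forms
$\Omega_\tau=\alpha\,dx_1\wedge dx_2+\tau\,d\lambda$, $\tau\in[0,1]$, are area
forms on the fibres of $\cC\to T$. Let $v_\tau$ be the vertical vector field for
which $\lambda+\iota_{v_\tau}\Omega_\tau$ vanishes on the fibres, and let
$\psi_\tau$ be its flow. Then
$$
\psi_1^*(\Omega|_\cC)=\alpha\,dx_1\wedge dx_2+d\lambda',\qquad
\lambda'=\int_0^1\psi_\tau^*(\lambda+\iota_{v_\tau}\Omega_\tau)\,d\tau,
$$
and $\lambda'$ vanishes on the fibres.

The normal bundle of $\cC$ is trivial. So the symplectic neighbourhood theorem
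with parameters extends $\psi_1$ to an embedding $j$ which is symplectic on each
fibre. The difference
$\Theta=j^*\Omega-\alpha\,dx_1\wedge dx_2-\omega_\Delta$ is closed, vanishes on
the fibres, and restricts to $d\lambda'$ on $T\times C\times\{0\}$. The radial
contraction of $\Delta$ preserves the fibres, so the homotopy formula gives
$\Theta=d\lambda''$ with $\lambda''$ vanishing on the fibres. Subtract
$d(\varphi\lambda'')$ from $\Omega$, where $\varphi$ is a cutoff function equal to
$1$ near $\cC$, and shrink $\Delta$.
\end{proof}

This modification changes neither $\kappa(\cY)$ nor the form on $T\times U$.

\subsection{Knot surgery}
We perform the construction of Fintushel and Stern \cite{FS} in every fibre. Fix
$n$, and choose a fibred knot in $S^3$ of genus $\gamma$, where
$2\gamma-1\ge n+1$. Let $Z$ be the product of $S^1$ with the zero surgery on this
knot. It fibres over the torus, with fibre $\Sigma$ of genus $\gamma$ and a
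section $S$ of self-intersection zero. The complement of a neighbourhood of $S$ is
the product of $S^1$ with the knot exterior, and the meridian of $S$ is the
longitude of the knot. Give $Z$ a symplectic form for which $S$ and $\Sigma$ are
symplectic, $S$ has area $\alpha$, and $\Sigma$ has rational area.

Identify a neighbourhood of $S$ with $C\times\Delta$, taking $\Delta$ to be small
and of rational area. As in the symplectic sum \cite{Gom}, glue
$\cY\setminus\cC$ to $T\times(Z\setminus S)$ along
$T\times C\times(\Delta\setminus0)$, using Lemma~\ref{lem:nbhd} and the
area-preserving map which turns the punctured disc inside out. The two closed
forms match. We obtain a symplectic fibration $E\to T$ whose fibre $X$ is the
symplectic sum of $Y_0$ and $Z$. It is still trivial near the Lagrangian sphere
$A$. The cube of the form vanishes on $T\times(Z\setminus S)$ and near $\cC$, so
$$
\kappa(E)=\kappa(\cY)=-23.
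$$

\begin{lemma}\label{lem:topology}
The manifold $X$ is simply-connected, has a rational symplectic class, and has
minimal Chern number $2\gamma-1$. The monodromies $f,g$ of $E$ act trivially on
$H_*(X;\Z)$.
\end{lemma}

\begin{proof}
The sphere $E_8$ meets $\tilde C$ once, so $Y_0\setminus\tilde C$ is
simply-connected. The group $\pi_1(Z\setminus S)$ is normally generated by loops
in the gluing region. Hence $\pi_1(X)=1$. The Euler characteristic of $X$ is $12$,
so $H_2(X;\Z)\cong\Z^{10}$.

The map $H_2(Y_0\setminus\tilde C)\to H_2(Y_0)$ has image $\tilde C^\perp$. Its
kernel consists of rim tori, that is, products of loops in $\tilde C$ with the
meridian. The rim tori bound in $Z\setminus S$, because they are spanned by the
boundary of the knot exterior and the boundary of $S^1$ times a Seifert surface.
We thus get a map $\iota\colon\tilde C^\perp\to H_2(X)$ preserving intersection
numbers.

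Put $F=\iota(\tilde C)$. Let $\hat\Sigma\in H_2(X)$ be obtained by gluing $E_8$ to
$\Sigma$, after removing a normal disc from each; then $\hat\Sigma\cdot F=1$. We
have $\tilde C^\perp=\Z\tilde C\oplus P$, where
$P=\langle\tilde C,E_8\rangle^\perp$ is unimodular of rank $8$. So $\iota(P)$, $F$
and $\hat\Sigma$ span a unimodular lattice of rank $10$, which must be all of
$H_2(X)$. Also, $F^\perp=\iota(\tilde C^\perp)$.

The symplectic areas of these generators are rational by construction. Since
$c_1(Y_0)$ is dual to $\tilde C$, the class $c_1(X)$ vanishes on $F^\perp$.
Finally,
$$
c_1(X)\cdot\hat\Sigma=c_1(Y_0)\cdot E_8+c_1(Z)\cdot\Sigma-2
=1+(2-2\gamma)-2=1-2\gamma .
$$
This gives the minimal Chern number.

The map $f$ is the identity on $Z\setminus S$, and agrees with a monodromy of
$\cY$ on $Y_0\setminus\tilde C$. That monodromy acts trivially on homology,
because every class in $H^2(Y_0)$ extends over $\cY$. Hence $f_*$ fixes $F^\perp$
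pointwise. Then $f_*\hat\Sigma-\hat\Sigma$ is orthogonal to $F^\perp$, so it
equals $lF$ for some $l\in\Z$. The equality $(f_*\hat\Sigma)^2=\hat\Sigma^2$
forces $l=0$. The same applies to $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torelli}]
If $n=2$, take $M=X$. The sphere $A$ is heavy by Lemma~\ref{lem:sphere}. The claim
follows from Theorem~\ref{th:obstruction} and Lemma~\ref{lem:topology}.

Suppose that $n\ge4$. Let $X'$ be a product of projective K3 surfaces and at most
one quintic threefold, of total complex dimension $n-2$, with an integral K\"ahler
form $\omega'$. Take $M=X\times X'$. It is simply-connected and has minimal Chern
number $2\gamma-1\ge n+1$. At most one of its factors has odd cohomology, so its
even cohomology is generated by $H^2$. The fibration $E\times X'\to T$ is trivial
near $A\times X'$, which is heavy by Lemma~\ref{lem:sphere} and
Theorem~\ref{th:product}. Moreover,
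$$
\kappa(E\times X')=\binom{n+1}{3}\,\kappa(E)\int_{X'}(\omega')^{n-2}\ne0 .
$$
By Theorem~\ref{th:obstruction}, the maps $f\times\id$ and $g\times\id$ generate a
subgroup $G\cong\Z^2$ with no realisable subgroup of finite index.

A diffeomorphism of a closed simply-connected 4-manifold which acts trivially on
homology is smoothly pseudo-isotopic to the identity \cite{Kre,Qui}. So
$f\times\id$ and $g\times\id$ are pseudo-isotopic to the identity of $M$. On a
closed simply-connected manifold of dimension at least five, pseudo-isotopy
implies isotopy \cite{Cer}. Therefore $G$ maps trivially to $\pi_0\Diff(M)$.
\end{proof}

\end{document}
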